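\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{observation}{Observation}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\def\calP{\mathcal{P}}
\def\calF{\mathcal{F}}
\def\calN{\mathcal{N}}
\def\tO{\widetilde{O}}
\def\eps{\varepsilon}
\def\opt{\mathrm{OPT}}
\def\val{\mathrm{val}}
\def\first{\mathit{first}}
\def\last{\mathit{last}}

\title{Minimum-Cost Flows among Obstacles in the Plane\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given disjoint polygonal obstacles in the plane and points with supplies and demands, we wish to move the supplies to the demands along obstacle-avoiding paths of least total length. For a single unit of supply this is the Euclidean shortest path problem, which Hershberger and Suri [SIAM J. Comput. 1999] and Wang [STOC 2021] solved in near-linear time. For the general problem, the standard methods either build the visibility graph, which may have quadratic size, or take time polynomial in the inverse of the allowed error. We present a randomized algorithm that finds a solution within an additive $\eps$ of the optimum in $n^{1+o(1)}\log^{O(1)}(U/\eps)$ expected time, where $n$ is the number of points and obstacle vertices and $U$ bounds the input numbers. The number of obstacles is unrestricted, and an arbitrary capacitated network of size $O(n)$ may be attached to the points. In particular, the geodesic earth mover's distance and minimum-cost geodesic bipartite matchings can be computed to any inverse-polynomial accuracy in almost-linear time. Our main tool turns shortest path maps into a directed graph of near-linear size that approximates the reduced costs of all visibility edges.
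\end{abstract}

\section{Introduction}
\label{sec:intro}

Consider a collection $\calP$ of disjoint simple polygons in the plane, called {\em obstacles}, and the {\em free space} $\calF$ that remains when their interiors are removed. The {\em geodesic distance} between two points of $\calF$ is the length of a shortest path joining them in $\calF$. Some points of $\calF$, the {\em terminals}, have integer supplies or demands. In the {\em geodesic transportation problem} we must meet all demands, and each unit pays the geodesic distance that it travels. Let $n$ be the number of terminals and obstacle vertices. This is the discrete form of Monge's problem with obstacles~\cite{Cav}, and its optimal value is the geodesic earth mover's distance. With unit supplies and demands it becomes bipartite matching, which arises, e.g., when interchangeable robots are assigned to targets~\cite{SYZH}.

The case of one source and one sink is well understood. One can search the visibility graph~\cite{GM}, but that graph may have $\Theta(n^2)$ edges. Mitchell~\cite{Mit} broke the quadratic barrier with the continuous Dijkstra method, and Hershberger and Suri~\cite{HS} reached $O(n\log n)$ time. Wang~\cite{Wang} obtained $O(n+h\log h)$ time for $h$ obstacles in a triangulated free space. Together with Chan's recent triangulation algorithm~\cite{Chan}, this is optimal.

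In graphs, minimum-cost flow is now almost as fast as shortest paths: it takes $m^{1+o(1)}$ time for $m$ arcs with polynomially bounded integer data~\cite{CKLPPS,BCK}. Among obstacles, to our knowledge, the quadratic barrier has remained. Running these algorithms on the visibility graph takes $n^{2+o(1)}$ time. Running them on Clarkson's cone graph~\cite{Cla}, which has $O(n/\eps)$ edges, gives a $(1+\eps)$-approximation, but saves nothing once $\eps\leq 1/n$.

The problem without obstacles has a long history, e.g.,~\cite{Vai,SA,Sha,AFPVX,KNP,FL}. It can be solved exactly in $O(n^2\log^{O(1)}n)$ time~\cite{AFPVX}, and Sharathkumar~\cite{Sha} matched points with bounded integer coordinates in roughly $n^{3/2}$ time. There are also near-linear approximation schemes whose running times are polynomial in $1/\eps$~\cite{SA,KNP,FL}. The exact algorithms rely on dynamic weighted nearest-neighbor searching, and obstacles make such tools expensive. The known structures for fast distance queries between two points need space of high polynomial degree~\cite{CM,BMS,Wang26}, and covering a visibility graph by bipartite cliques may require size $\Omega(n^2/\log^2 n)$~\cite{AAAS}.

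\subsection{Our result}

We show that the geodesic transportation problem can be solved to within an additive $\eps$ in
\[
n^{1+o(1)}\log^{O(1)}(U/\eps)
\]
expected time, where $U$ bounds the coordinates and the supplies. The input may also contain directed {\em links} with capacities and arbitrary, possibly negative, costs. Hence the result covers partial matchings, capacitated assignments, and flows that combine free motion with a transit network.

The algorithm is a reduction to polylogarithmically many ordinary minimum-cost flow problems of near-linear size. The factor $n^{o(1)}$ comes only from solving those, and a near-linear solver, such as the one announced in~\cite{NL}, would make it polylogarithmic. The answer is not exact, but each additional bit of accuracy is cheap: the time is polynomial in the number of bits. The approach has two parts.

\paragraph{Covering the edges of small slack.}
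A dual solution is a function $\phi$ that is $1$-Lipschitz in the geodesic distance. It gives each directed visibility edge $uv$ a nonnegative {\em slack}, or reduced cost, $|\overline{uv}|+\phi(u)-\phi(v)$. We approximate all slacks within a polylogarithmic factor. An ordinary spanner does not do this, because a slack can be far smaller than the length of its edge.

For a threshold $\Delta$, we start a wavefront from every vertex $v$ at time $\phi(v)$ minus a random multiple of $\Delta$. An edge of slack at most $\Delta$ may cross many cells of the resulting shortest path map, but we show that these cells belong to only polylogarithmically many sources. This lets us decompose the plane recursively along shortest paths of the map, so that the edge crosses few of the separating paths around its endpoints. For each vertex we then compute how early it can join each of those paths, and how late it can be reached from them. These computations never test visibility. They use single-source shortest path maps in pieces of the domain.

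Several ingredients come from graph algorithms. Recording earliest and latest connections to directed separator paths is the idea of Thorup's oracles for planar digraphs~\cite{Tho}. His construction reads the whole graph, and the planarized visibility graph may have $\Theta(n^4)$ vertices. Random start times are due to Linial and Saks~\cite{LS} and Miller, Peng, and Xu~\cite{MPX}. We also use Baker's layering~\cite{Bak}, fundamental-cycle separators~\cite{LT}, and Reif's recursion along shortest paths~\cite{Reif}.

\paragraph{The flow algorithm.}
We solve the flow problem on a sparse network that overestimates the slacks, and move $\phi$ a small step toward the dual solution of that network. Each such round closes an inverse-polylogarithmic fraction of the duality gap. This resembles the use of potentials to turn approximate shortest paths into exact ones~\cite{KS}. Solving a dense transport problem through a sequence of sparse ones is also common in practice~\cite{Sch}.

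\paragraph{Outline.}
Section~\ref{sec:pre} states the problem and the two known results we need. Section~\ref{sec:cover} covers the edges of small slack. Section~\ref{sec:flow} gives the flow algorithm and the main theorem.

\section{Preliminaries}
\label{sec:pre}

We enclose the input in a square, which changes no geodesic distance, so $\calF$ is a closed connected subset of $[-U,U]^2$. Let $d(p,q)$ be the geodesic distance. We say that $p$ {\em sees} $q$ if $\overline{pq}\subseteq\calF$.

\paragraph{The flow problem.}
The {\em nodes} form a set $W$. It consists of a set $V\subset\calF$, which includes all vertices of $\calF$, and possibly further nodes that have no location. Each node $v$ has an integer demand $b(v)$, and a negative demand is a supply. Each {\em link} $e=(p,q)$ is an ordered pair of nodes with an integer capacity $k_e$ and a real cost $c_e$. A {\em flow} sends an integer amount $f_e\in[0,k_e]$ along each link and makes finitely many {\em shipments}, so that inflow minus outflow is $b(v)$ at every node. A shipment moves an integer amount $a>0$ from $u\in V$ to $v\in V$ at cost $a\cdot d(u,v)$, and a link costs $f_ec_e$. We assume that a flow exists and write $\opt$ for the least cost.

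Let $n$ be the number of nodes and links, and let $U\geq 2$ also bound all $|b(v)|$, $k_e$, and $|c_e|$. Put $M=nU$, so that $\sum_v|b(v)|+\sum_e k_e\leq M$. By the triangle inequality it suffices to consider flows in which no point both sends and receives shipments. These ship at most $M$ units, and our output will be of this kind. For $0<\eps<1$, let $\ell=\log(nU/\eps)$. The notation $\tO(\cdot)$ hides a factor $\ell^{O(1)}$. It is enough to achieve error $O(\eps)$.

We use the real RAM with square roots and random numbers, together with the usual integer word operations. Every number that we round is at most $2^{O(\ell)}$ times the rounding unit, so rounding can be done by binary search.

Because distances may be changed by $\eps/M$, we can assume that $V$ is exactly the vertex set of $\calF$ and is in general position. To arrange this, make each terminal on the boundary a vertex, and put a tiny triangular obstacle at each other terminal. Then triangulate $\calF$ and move every vertex by a random vector, short enough that all triangles are distorted negligibly. In particular, no three vertices are collinear.

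\paragraph{Potentials.}
A {\em potential} is a function $\phi:W\to\mathbb{R}$. The {\em slack} of $u,v\in V$ is
\[
r_\phi(u,v)=d(u,v)+\phi(u)-\phi(v),
\]
and $\phi$ is {\em feasible} if all slacks are nonnegative. The {\em value} of $\phi$ is
\[
\val(\phi)=\sum_{v\in W}b(v)\phi(v)+\sum_{e=(p,q)}k_e\min\{0,\ c_e+\phi(p)-\phi(q)\}.
\]
This is a concave function of $\phi$, and adding a constant to $\phi$ does not change it.

\begin{observation}\label{obs:dual}
If $\phi$ is feasible, then $\val(\phi)\leq\opt$.
\end{observation}
\begin{proof}
The cost of any flow equals $\sum_v b(v)\phi(v)+\sum_{e=(p,q)} f_e\,(c_e+\phi(p)-\phi(q))$ plus the sum of $a\cdot r_\phi(u,v)$ over its shipments.
\end{proof}

\paragraph{Known results.}
The first is the shortest path map for sources with delays.

\begin{lemma}[Hershberger and Suri~\cite{HS}; see also~\cite{HKS}]\label{lem:spm}
Suppose some vertices $s$ of a polygonal domain with $m$ vertices are sources with real delays $w(s)$, and let $\psi(x)=\min_s\{w(s)+d(s,x)\}$. The shortest path map of $\psi$ has size $O(m)$ and can be computed in $O(m\log m)$ time.
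\end{lemma}

Each cell of the map has an {\em anchor} $a$, a vertex of the domain. For every point $x$ of the closed cell, $\overline{ax}$ lies in the closed cell and $\psi(x)=\psi(a)+|\overline{ax}|$. An edge of the map is a piece of the domain boundary, a {\em window} (a segment prolonging the shortest path to a vertex), or a {\em wall} (a hyperbolic arc where paths from two anchors tie). For a single source one may also use~\cite{Wang}.

We also apply the single-source case to {\em cut domains}. These are obtained by cutting $\calF$ along noncrossing segments and keeping some of the resulting faces, edges, and vertices. The boundary of a cut domain may touch itself, and paths may use passages of width zero. As usual, an infinitesimal displacement of the boundary turns each component into an ordinary domain.

\begin{lemma}[\cite{CKLPPS,BCK,BNW}]\label{lem:mcf}
Consider a network with $m$ arcs whose demands, capacities, and costs are integers of absolute value at most $C$. In $m^{1+o(1)}\log^{O(1)}C$ expected time one can either report that it is infeasible, or find an integral minimum-cost flow and node potentials $\chi$ with the following property. For each arc $(p,q)$, the difference $\chi(q)-\chi(p)$ is at most its cost if the arc is not saturated, and at least its cost if the arc carries flow.
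\end{lemma}

The flow is given by~\cite[Theorem 1.1]{BCK}. The potentials are distances in the residual network, which can be computed by~\cite{BNW}.

\section{Covering the edges of small slack}
\label{sec:cover}

In this section we fix a feasible potential $\phi$ and a threshold $\Delta>0$. An ordered pair $(u,v)$ of distinct vertices is {\em cheap} if $u$ sees $v$ and $r_\phi(u,v)\leq\Delta$. There may be quadratically many cheap pairs, so we represent them implicitly. A {\em list} is a sequence of entries, each of which is a vertex of $V$ marked as a {\em tail} or a {\em head}. A family of lists {\em covers} $(u,v)$ if, in one of the lists, $u$ occurs as a tail before $v$ occurs as a head. Let $L=\lceil c\ell\rceil$ for a large constant $c$. We will prove the following.

\begin{lemma}\label{lem:cover}
There is a number $\alpha=O(\ell^4)$, independent of $\phi$ and $\Delta$, for which we can compute in $\tO(n)$ time lists of total length $\tO(n)$ such that:
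\begin{enumerate}
\item every covered pair $(u,v)$ has $r_\phi(u,v)\leq\alpha\Delta$;
\item with probability at least $1-2^{-L/2}$, every cheap pair is covered.
\end{enumerate}
\end{lemma}

Section~\ref{sec:random} builds a random shortest path map, and Sections~\ref{sec:bands} and~\ref{sec:discs} derive a decomposition of the plane from it. Section~\ref{sec:transfer} describes a subroutine for crossing one piece of the decomposition. The lists are built in Section~\ref{sec:lists} and analyzed in Section~\ref{sec:correct}.

\subsection{A shortest path map with random delays}
\label{sec:random}

For each $z\in V$, independently draw an integer $g_z\geq0$ with $\Pr[g_z\geq j]=2^{-j}$, truncated at $L$, and a uniform $\xi_z\in[0,1]$. The $\xi_z$ serve only to avoid ties. Make $z$ a source with delay $w(z)=\phi(z)-(g_z+\xi_z)\Delta$, and compute the shortest path map of
\[
\psi(x)=\min_{z\in V}\{w(z)+d(z,x)\}.
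\]
A source attaining the minimum is {\em nearest} to $x$. Since $\phi$ is feasible,
\begin{equation}\label{eq:close}
\phi(v)-(L+1)\Delta\leq\psi(v)\leq\phi(v)\qquad\text{for all } v\in V.
\end{equation}

The {\em excess} of a path $\pi$ from $x$ to $y$ in $\calF$ is $|\pi|+\psi(x)-\psi(y)$. Excess adds up under concatenation. It is nonnegative because $\psi$ is $1$-Lipschitz, so a subpath has no more excess than the whole path. A directed path of excess zero is {\em tight}. Every tight path is a shortest path. For points of a tight path, we write $x\preceq y$ if $x$ comes no later than $y$.

\begin{lemma}\label{lem:few}
With probability at least $1-2^{-L/2}$, the following holds for every cheap pair $(u,v)$: at most $L(L+3)$ sources are nearest to some point of $\overline{uv}$.
\end{lemma}
\begin{proof}
Fix a cheap pair, and let $p(t)$ be the point of $\overline{uv}$ at distance $t$ from $u$. Fix the $\xi_z$ as well, and define
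\[
a_z(t)=\frac{\phi(z)+d(z,p(t))-\phi(u)-t}{\Delta}-\xi_z .
\]
The sources nearest to $p(t)$ are those with the largest {\em score} $g_z-a_z(t)$. By the triangle inequality, $a_z$ is nonincreasing, so scores never decrease with $t$. At $t=|\overline{uv}|$ the numerator is at least $\phi(v)-\phi(u)-|\overline{uv}|\geq-\Delta$. Hence $a_z(t)\geq-2$ for all $t$. Also $a_u(t)=-\xi_u\leq0$. The largest score therefore always lies in $[0,L+2]$.

We analyze the untruncated $g_z$, and count it as a failure if one of them exceeds $L$. This has probability at most $n2^{-L}$. For $j\in\{0,\ldots,L+2\}$, let $S_j(t)$ be the set of sources with score at least $j$. Call $(j,t)$ {\em bad} if $|S_j(t)|\geq L$ and $S_{j+1}(t)=\emptyset$. Conditioned on $S_j(t)$, its members belong to $S_{j+1}(t)$ independently, each with probability at least $1/2$. So a fixed $(j,t)$ is bad with probability at most $2^{-L}$.

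When all $g_z\leq L$, these sets depend on $t$ only through the integers $\min\{\lceil a_z(t)\rceil,L+1\}$, $z\in V$. Each of them is monotone in $t$ and lies in $[-2,L+1]$, so together they take at most $n(L+3)+1$ combinations of values. We take a union bound over one $t$ for each combination, all $j$, and all cheap pairs. The total failure probability is $O(n^3L^22^{-L})\leq2^{-L/2}$.

Suppose there is no failure, and fix $j$. Consider the sources that are nearest at some time when the largest score is in $[j,j+1)$. Choose one such time for each, and let $t^*$ be the latest. All these sources belong to $S_j(t^*)$, while $S_{j+1}(t^*)$ is empty. Thus there are fewer than $L$ of them. Summing over $j$ proves the lemma.
\end{proof}

\subsection{Levels and bands}
\label{sec:bands}

We next replace the map by a plane graph in which every edge that can be crossed is tight.

\begin{lemma}\label{lem:graph}
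In $O(n\log n)$ time we can build a connected plane graph $G$ of size $O(n)$, whose vertices include $V$ and whose faces have $O(1)$ edges each, such that:
\begin{enumerate}
\item $\calF$ is a union of closed polygonal faces, called {\em free};
\item every edge meeting the interior of $\calF$ is tight in one direction;
\item $G$ has a spanning forest, with roots in $V$, whose edges are tight when directed away from the roots;
\item for each point $x$ of a closed free face, the face has a vertex whose root is nearest to $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
In each cell of the map, join the anchor to every vertex of the cell by a segment, called a {\em spoke}. Spokes are tight, and every window is part of a spoke. They divide the cell into {\em sectors}, each bounded by two spokes and by either a wall or a piece of a boundary edge. A vertex of the map that is not in $V$ ends a shortest path that cannot be prolonged, so it is not interior to a spoke. As no three points of $V$ are collinear, each spoke consists of at most two edges.

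Delete the walls. Each face in $\calF$ is now one sector or the union of two, so it has at most eight edges. Triangulate the obstacles and the exterior of the square by dummy edges, which need not be straight. This gives $G$ and the first two properties.

The roots are the sources $z$ with $\psi(z)=w(z)$. Every other vertex is reached by a shortest path that ends with a spoke, and we take the last edge of that spoke as its parent edge. The function $\psi$ strictly decreases toward parents, so we obtain a forest. Finally, if $x$ lies in a closed sector with anchor $a$, then the forest path to $a$ followed by $\overline{ax}$ is tight. Hence the root of $a$ is nearest to $x$.
\end{proof}

Contract each tree of the forest, and run a breadth-first search in the contracted graph from an arbitrary tree, whose root we call $o$. The {\em level} of a vertex of $G$ is the depth of its tree in this search. The levels of adjacent vertices differ by at most one. Adding one {\em connecting edge} of $G$ for each edge of the search tree extends the forest to a spanning tree $T$ of $G$. Let $T[z]$ be the path from $z$ to $o$ in $T$. It visits at most one tree of the forest on each level.

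For an integer $R=O(L^2)$ with a sufficiently large constant, the {\em bands} are the intervals $[jR,(j+2)R]$, $j=0,1,\ldots$

\begin{lemma}\label{lem:band}
If the event of Lemma~\ref{lem:few} holds, then for every cheap pair $(u,v)$, one band contains the levels of all vertices of all closed free faces that meet $\overline{uv}$.
\end{lemma}
\begin{proof}
The boundaries of these faces form a connected subgraph of $G$, so the levels in question are consecutive integers. By Lemma~\ref{lem:graph}(4), each is within $O(1)$ of the level of a source that is nearest to a point of $\overline{uv}$. By Lemma~\ref{lem:few}, there are at most $R$ such levels.
\end{proof}

For a band $I$, a face is an {\em $I$-face} if one of its vertices has its level in $I$. Each face is an $I$-face for $O(1)$ bands.

\subsection{A hierarchy of discs}
\label{sec:discs}

Regard $G$ as drawn on the sphere. The duals of the edges outside $T$ form a spanning tree $T^*$ on the faces. It has bounded degree, so deleting a suitable edge splits it into two parts of comparable size. Doing this recursively gives a binary hierarchy of depth $O(\log n)$. We call its members {\em clusters}. A cluster $\mu$ is a set of $|\mu|$ faces, and the leaves are single faces.

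Each cluster $\mu$ has a {\em frame} $\Gamma_\mu$, a connected subgraph of $G$. The frame of the top cluster is the vertex $o$. If $\mu$ is split by deleting the dual of an edge $e=zz'$, then both children have the frame $\Gamma_\mu\cup\{e\}\cup T[z]\cup T[z']$.

\begin{observation}\label{obs:disc}
The faces in $\mu$ are exactly the faces of $G$ that lie in one face $\Omega_\mu$ of $\Gamma_\mu$.
\end{observation}
\begin{proof}
If $\mu$ has depth $k$, then $\Gamma_\mu$ is a subtree of $T$ plus $k$ edges, so it has $k+1$ faces. Deleting the duals of these $k$ edges splits $T^*$ into $k+1$ components, one of which is $\mu$. No remaining edge of $T^*$ crosses $\Gamma_\mu$. So each component lies in one face of $\Gamma_\mu$, and each face contains exactly one component.
\end{proof}

Since the frame is connected, $\Omega_\mu$ is an open disc. The discs of two siblings are disjoint and lie in the disc of their parent. The disc of a leaf is its open face. For $\mu$ below the top, let $\overline{\Omega}_\mu$ be the closed disc obtained by gluing the closed faces of $\mu$ along their edges outside $\Gamma_\mu$. A frame edge may appear twice on its boundary.

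\paragraph{Tracks.}
When $\mu$ is split, the new frame edges are $e$ and initial parts of $T[z]$ and $T[z']$, which we take to be edge-disjoint. They lie in $\Omega_\mu$, so there are $O(|\mu|)$ of them. We group the tight ones into tight paths, called {\em tracks}. The edge $e$ and each connecting edge, if tight, is a track by itself. Within a tree of the forest, each of the two paths first moves toward the root of that tree and then away from it. This gives at most two tracks, both directed away from the turning vertex. Thus every tight edge of a frame is on exactly one of its tracks, and the track is the same in all descendant frames.

An {\em $I$-track} is a track whose vertices all have their levels in the band $I$. One split creates $O(1)$ tracks on each level, so a frame has $O(R\log n)$ $I$-tracks.

An {\em $I$-side} of $\mu$ is a maximal stretch of the boundary of $\overline{\Omega}_\mu$ that runs along one side of one $I$-track. We direct it like its track. The boundary leaves a track only at an end of the track or at a branching vertex of the frame, and the branching vertices have total degree $O(\log n)$. Hence there is a number
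\[
\lambda=O(R\log n)=O(\ell^3)
\]
that bounds both the number of $I$-tracks of any frame and the number of $I$-sides of any cluster.

Let $D(\mu,I)\subseteq\overline{\Omega}_\mu$ consist of those points of the closed $I$-faces of $\mu$ that belong to $\calF$. This is a cut domain, and it contains all $I$-sides of $\mu$. For fixed $\mu$, these domains have total size $O(|\mu|)$. All domains, tracks, and sides can therefore be listed in $\tO(n)$ time.

\subsection{Crossing a disc}
\label{sec:transfer}

Put $\Delta'=(L+3)\Delta$. Let $D=D(\mu,I)$, and let $A$ and $A'$ be two distinct $I$-sides of $\mu$. For $x\in A$, let $e(x)$ be the earliest point of $A'$ that can be reached from $x$ by a path in $D$ of excess at most $\Delta'$, if there is one. The next lemma does at least as well as $e(x)$ for many points at once, at the price of doubling the excess.

\begin{lemma}{\bf (Transfer operation)}\label{lem:transfer}
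Let $X\subset A$ be finite, and let $m$ be $|X|$ plus the size of $D$. In $O(m\log^2m)$ time we can find all $x\in X$ for which $e(x)$ exists, and for each of them a point $y(x)\preceq e(x)$ of $A'$ that is reachable from $x$ with excess at most $2\Delta'$.
\end{lemma}
\begin{proof}
Moving forward along $A$ or $A'$ adds no excess. Hence $e(x)$ exists if and only if the last point of $A'$ is reachable from $x$ with excess at most $\Delta'$. One shortest path map from that point decides this for all of $X$. Let $x_1\prec\cdots\prec x_k$ be the points that remain. For the same reason, $e(x_1)\preceq\cdots\preceq e(x_k)$.

For a single $x_i$, the shortest path map from $x_i$ divides $A'$ into $O(m)$ pieces, on each of which the distance has an explicit formula. Since $\psi$ grows at unit rate along $A'$, this yields $e(x_i)$ and a shortest path $\pi_i$ from $x_i$ to $e(x_i)$ in $O(m\log m)$ time. There are two cases.

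Suppose $A$ and $A'$ run in the same direction around the disc. Then $x_1,x_i,e(x_1),e(x_i)$ appear in this cyclic order, so $\pi_i$ meets $\pi_1$. Following $\pi_i$ to a common point and then $\pi_1$ reaches $e(x_1)$ with excess at most $2\Delta'$. We compute only $e(x_1)$, and set $y(x_i)=e(x_1)$ for all $i$.

Suppose they run in opposite directions. We compute $\pi_1$ and $\pi_k$ and process the index pair $(1,k)$ recursively. Whenever $\pi_i$ is computed, we set $y(x_i)=e(x_i)$. A pair $(a,b)$ with $b>a+1$ is processed as follows.
\begin{itemize}
\item If $\pi_a$ and $\pi_b$ meet, set $y(x_i)=e(x_a)$ for all $a<i<b$ and stop. This is valid: from $x_i$ we can follow $A$ to $x_b$, then $\pi_b$ to a common point, and then $\pi_a$.
\item Otherwise call the pair {\em active}, and let $D_{ab}$ be the part of $D$ between the two paths, including both. Each excursion of a path out of $D_{ab}$ starts and ends on the same one of $\pi_a$ and $\pi_b$, and can be replaced by a subpath of it. So distances in $D_{ab}$ equal those in $D$. For the median index $i$, the point $e(x_i)$ lies between $e(x_a)$ and $e(x_b)$. We therefore compute $e(x_i)$ and $\pi_i$ inside $D_{ab}$, split $D_{ab}$ along $\pi_i$, and process $(a,i)$ and $(i,b)$.
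\end{itemize}

The paths bend only at vertices of $D$, so the size of $D_{ab}$ is proportional to one plus the number of vertices of $D$ in it. At a given recursion depth, a vertex lies in the domains of at most two active pairs. Indeed, a point in three of them would lie on both bounding paths of the middle one, and these are disjoint. Each of the $O(\log m)$ depths thus takes $O(m\log m)$ time.
\end{proof}

\subsection{Building the lists}
\label{sec:lists}

For a face $f$, let $\calN(f)$ consist of the leaf $f$ and the siblings of all clusters containing $f$. These $O(\log n)$ clusters partition the faces of $G$. Their discs are pairwise disjoint and have their boundaries in $\Gamma_f$.

A {\em port} is a triple $\sigma=(u,f,I)$, where $f$ is a free $I$-face and $u\in V$ is a vertex of $f$. There are $O(n)$ ports. For each port and each $I$-track $Q$ of $\Gamma_f$, we maintain a point $\first_\sigma(Q)$, initially undefined. It is the earliest point of $Q$ that has been {\em offered} to the port so far. We run $\lambda$ steps.

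\begin{itemize}
\item In step $1$, for each port $(u,f,I)$ and each $I$-side of the leaf $f$, offer the earliest point of that side reachable from $u$ inside $f$ with excess at most $\Delta'$, if there is one. This takes constant time per port.
\item In each later step, consider every cluster $\mu$, every band $I$, and every ordered pair $(A,A')$ of distinct $I$-sides of $\mu$. Let $Q$ be the track of $A$. Each port $\sigma=(u,f,I)$ with $\mu\in\calN(f)$ contributes the earliest point $x\in A$ with $x\succeq\first_\sigma(Q)$, if there is one. Here we use the values from the end of the previous step. Apply one transfer operation to all contributed points, and offer each resulting $y(x)$ to the ports that contributed $x$.
\end{itemize}

Reversing all paths and replacing $\psi$ by $-\psi$ preserves excess. The same procedure, run in this reversed setting on the same discs and tracks, computes a point $\last_\sigma(Q)$. It is the latest point found on $Q$ from which the vertex of $\sigma$ can be reached.

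We make one list for each track $Q$. For every port $\sigma$ with vertex $u$, it has a tail $u$ at position $\first_\sigma(Q)$ and a head $u$ at position $\last_\sigma(Q)$, whenever these are defined. The entries are sorted along $Q$, with tails before heads at equal positions. In addition, if $u,v\in V$ are vertices of one free face and are joined inside it by a path of excess at most $\Delta'$, we make a list with just the tail $u$ and the head $v$.

\paragraph{Time analysis.}
The domains $D(\mu,I)$ have total size $O(n\log n)$, and each port is used by $O(\log n)$ clusters. A step makes at most $\lambda^2$ transfer operations per domain, so it takes $O(\lambda^2n\log^3n)$ time. The total time is $\tO(n)$, and the lists have total length $O(\lambda n)$.

\subsection{Proving Lemma~\ref{lem:cover}}
\label{sec:correct}

By induction, a point offered to a port in step $j$ is reachable from its vertex with excess at most $2j\Delta'$. The symmetric statement holds for the reversed procedure. If $(u,v)$ is covered by the list of a track, we can go from $u$ to the track, move forward along it, and continue to $v$. So every covered pair is joined by a path of excess at most $4\lambda\Delta'$. By~\eqref{eq:close},
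\[
r_\phi(u,v)\leq4\lambda\Delta'+(L+1)\Delta\leq\alpha\Delta,\qquad\text{where }\alpha=(4\lambda+1)(L+3)=O(\ell^4).
\]
This proves the first statement, for every outcome of the random choices.

For the second, assume the event of Lemma~\ref{lem:few}. Let $(u,v)$ be cheap, and let $I$ be the band given by Lemma~\ref{lem:band}. By~\eqref{eq:close}, the excess of $\overline{uv}$ is at most $(L+2)\Delta$. We perturb the segment into a path $P=u\,u'\,v'\,v$. Here $u'$ and $v'$ are very close to $u$ and $v$, in open free faces $f$ and $g$ incident to $u$ and $v$ respectively, and $\overline{u'v'}$ lies in the interior of $\calF$ and avoids the vertices of $G$. For a small enough perturbation, $P$ has excess less than $\Delta'$, its first and last segments cross no edge, and it meets only faces whose closures meet $\overline{uv}$. Both $\sigma=(u,f,I)$ and $\tau=(v,g,I)$ are ports.

Every edge crossed by $P$ is tight and has the levels of its ends in $I$. If it is a frame edge, then its track is an $I$-track, because a track either is a single edge or stays on one level. Moreover, $P$ crosses each track at most once. Otherwise the track, being a shortest path, would contain the piece of $\overline{u'v'}$ between two crossings.

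\begin{lemma}\label{lem:first}
Let $x$ be a point of $P$, other than its ends, that lies in no disc $\Omega_\mu$ with $\mu\in\calN(f)$. Then $x$ lies on an $I$-track $Q$ of $\Gamma_f$, and $\first_\sigma(Q)\preceq x$ when the procedure ends.
\end{lemma}
\begin{proof}
Such a point is on the boundary of one of the discs, so it is a crossing of $P$ with $\Gamma_f$. Let $x_1,\ldots,x_k$ be these points in order along $P$. They lie on distinct $I$-tracks $Q_1,\ldots,Q_k$, so $k\leq\lambda$. We show that $\first_\sigma(Q_j)\preceq x_j$ after step $j$.

The part of $P$ before $x_1$ lies in $f$, which settles $j=1$. The part strictly between $x_j$ and $x_{j+1}$ lies in a single disc $\Omega_\mu$ with $\mu\in\calN(f)$. It gives a path in $D(\mu,I)$ from an $I$-side $A$ on $Q_j$ to an $I$-side $A'$ on $Q_{j+1}$. By induction, in step $j+1$ the port $\sigma$ contributes a point $x'\preceq x_j$ of $A$. Following $A$ from $x'$ to $x_j$, and then $P$, reaches $x_{j+1}$ with excess at most $\Delta'$. Hence $y(x')\preceq e(x')\preceq x_{j+1}$.
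\end{proof}

If $P$ crosses no edge, then $f=g$ and $(u,v)$ has a list of its own. Otherwise, let $\mu=f$ if $f=g$, and let $\mu$ be the largest cluster containing $f$ but not $g$ if $f\neq g$. In both cases $P$ leaves $\Omega_\mu$ before it ends. Let $x$ be the point where it first does so. It lies on a track $Q$ of $\Gamma_\mu$, and $\Gamma_\mu$ is part of both $\Gamma_f$ and $\Gamma_g$.

Every disc of $\calN(f)$ or $\calN(g)$ is open, and is either contained in $\Omega_\mu$ or disjoint from it. So none of them contains $x$. Lemma~\ref{lem:first} and its reversed form give
\[
\first_\sigma(Q)\preceq x\preceq\last_\tau(Q).
\]
Thus the list of $Q$ covers $(u,v)$, and Lemma~\ref{lem:cover} is proved.

\section{The flow algorithm}
\label{sec:flow}

Put $\beta=2(\alpha+2)$ and $\eta=\eps/(\beta nM)$. Write $\lceil x\rceil_\eta$ for $x$ rounded up to a multiple of $\eta$. We first round all link costs in this way, which changes the cost of any flow by at most $\eps$.

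The algorithm maintains a feasible potential $\phi$, initially zero. We keep it shifted so that it vanishes at a fixed vertex of $V$. Then $|\phi(v)|\leq3nU$ for all $v\in V$.

\subsection{The sparse network}

If $u$ sees $v$, then $r_\phi(u,v)\leq2|\overline{uv}|\leq6U$. We apply Lemma~\ref{lem:cover} for $\Delta=\eta,2\eta,4\eta,\ldots$, up to the first value that is at least $6U$. These are $O(\ell)$ thresholds. We say that the construction {\em succeeds} if all cheap pairs are covered at every threshold.

The network $H$ contains the nodes of $W$ with their demands, all links, and one new node of demand zero for each list entry. For a list with threshold $\Delta$, we add the following {\em new arcs}:
\begin{itemize}
\item an arc of cost $0$ from each entry to the next;
\item an arc of cost $\lceil\alpha\Delta-\phi(u)\rceil_\eta$ from $u$ to each entry that is a tail $u$;
\item an arc of cost $\lceil\phi(v)\rceil_\eta$ to $v$ from each entry that is a head $v$.
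\end{itemize}
The network has $\tO(n)$ arcs, and its costs divided by $\eta$ are integers of absolute value $2^{O(\ell)}$.

A {\em hop} is a path from $u\in V$ to $v\in V$ through the entries of one list. It exists exactly when that list covers $(u,v)$. Its cost $c$ satisfies
\begin{equation}\label{eq:hop}
\alpha\Delta\leq c+\phi(u)-\phi(v)\leq(\alpha+2)\Delta.
\end{equation}
By Lemma~\ref{lem:cover}(1), a hop from $u$ to $v$ costs at least $d(u,v)$. Conversely, suppose the construction succeeds and $u$ sees $v$. The smallest threshold that is at least $r_\phi(u,v)$ is at most $2r_\phi(u,v)+\eta$, so some hop from $u$ to $v$ has cost
\begin{equation}\label{eq:upper}
c\leq\phi(v)-\phi(u)+\beta\,(r_\phi(u,v)+\eta).
\end{equation}
In that case $H$ is feasible, since every shipment can be routed hop by hop along its shortest path.

By~\eqref{eq:hop}, every cycle of new arcs has positive cost. An optimal flow is therefore acyclic on the new arcs and sends at most $M$ units through each. We give the new arcs capacity $M+1$, so that they are never saturated, and apply Lemma~\ref{lem:mcf}. Let $Z$ be the optimal cost, and let $\chi$ be the resulting potentials.

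\begin{lemma}\label{lem:convert}
We have $\val(\chi)=Z$. Moreover, the optimal flow of $H$ can be turned, in $\tO(n)$ time, into a flow for the original problem with $\tO(n)$ shipments and cost at most $Z$.
\end{lemma}
\begin{proof}
The cost $Z$ equals $\sum_vb(v)\chi(v)$ plus the sum, over all arcs $(p,q)$, of the flow times $\text{cost}+\chi(p)-\chi(q)$. By Lemma~\ref{lem:mcf}, this term is zero for a new arc and is $k_e\min\{0,c_e+\chi(p)-\chi(q)\}$ for a link. This proves the first claim.

For the second, keep the flow on the links and decompose the flow on the new arcs into paths. We need only the ends and the amount of each path. Process the nodes in topological order, passing along the arcs sequences of parcels, each with an origin and an amount, stored in balanced trees. A node concatenates the sequences it receives, and adds a parcel of its own if its net outflow on new arcs is positive. It then splits off the required amount for each outgoing arc. The parcels left over become shipments that end at this node. Each arc splits at most one parcel, which gives the time and size bounds. A path from $u$ to $v$ is a sequence of hops, so it costs at least $d(u,v)$.
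\end{proof}

\subsection{Improving the potential}

The potential $\chi$ has a high value but need not be feasible. We move only part of the way toward it, and set
\[
\widetilde\phi=\Big(1-\frac1\beta\Big)\phi+\frac1\beta\,\chi,
\qquad
\phi'(v)=\min_{u\in V}\{\widetilde\phi(u)+d(u,v)\}\quad(v\in V),
\]
with $\phi'=\widetilde\phi$ on $W\setminus V$. One application of Lemma~\ref{lem:spm} computes $\phi'$. It is always feasible, being a minimum of $1$-Lipschitz functions on $V$.

\begin{lemma}\label{lem:step}
If the construction of $H$ succeeds, then
$\val(\phi')\geq(1-1/\beta)\val(\phi)+(Z-\eps)/\beta$.
\end{lemma}
\begin{proof}
Suppose $u$ sees $v$. New arcs are not saturated, so $\chi(v)-\chi(u)$ is at most the cost of any hop from $u$ to $v$. By~\eqref{eq:upper},
\[
\widetilde\phi(v)-\widetilde\phi(u)\leq\phi(v)-\phi(u)+r_\phi(u,v)+\eta=|\overline{uv}|+\eta .
\]
A shortest path between two vertices has fewer than $n$ segments. Hence $\widetilde\phi(v)-\widetilde\phi(u)\leq d(u,v)+n\eta$ for all $u,v\in V$, and so $\widetilde\phi-n\eta\leq\phi'\leq\widetilde\phi$. It follows that
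\[
\val(\phi')\geq\val(\widetilde\phi)-n\eta M=\val(\widetilde\phi)-\eps/\beta.
\]
By concavity and Lemma~\ref{lem:convert}, $\val(\widetilde\phi)\geq(1-1/\beta)\val(\phi)+Z/\beta$.
\end{proof}

\subsection{Putting everything together}

\begin{theorem}\label{thm:main}
Consider a feasible flow problem among disjoint polygonal obstacles, with $n$ obstacle vertices, nodes, and links in total, and with coordinates, demands, capacities, and costs bounded by $U$ in absolute value. For any $0<\eps<1$, a flow of cost at most $\opt+\eps$, and a number within $\eps$ of $\opt$, can be computed in $n^{1+o(1)}\log^{O(1)}(U/\eps)$ expected time. More precisely, the algorithm uses, in expectation, $O(\ell^5)$ applications of Lemma~\ref{lem:mcf} to networks with $\tO(n)$ arcs, and $\tO(n)$ further time.
\end{theorem}
\begin{proof}
Start with $\phi_0=0$. In round $i=0,\ldots,k-1$, build $H$ for $\phi_i$ with fresh random choices, let $Z_i$ be its optimal cost, and let $\phi_{i+1}$ be the improved potential. Put $Z^*=\min_iZ_i$ and $\gamma_i=Z^*-\val(\phi_i)$.

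Suppose all constructions succeed. Lemma~\ref{lem:step} and $Z_i\geq Z^*$ give
\[
\gamma_{i+1}\leq(1-1/\beta)\gamma_i+\eps/\beta,
\qquad\text{and hence}\qquad
\gamma_k\leq e^{-k/\beta}\gamma_0+\eps .
\]
Routing any flow hop by hop and using~\eqref{eq:upper} shows that $Z_0\leq\beta(nU)^{O(1)}$. Also $\val(\phi_0)\geq-(nU)^{O(1)}$. So a suitable $k=O(\beta\ell)=O(\ell^5)$ gives $\gamma_k\leq2\eps$. All constructions succeed with probability at least $1-O(k\ell\,2^{-L/2})\geq1/2$.

If some network is infeasible, or if $\gamma_k>2\eps$, we start again. The expected number of attempts is at most two. Whatever the random choices were, Observation~\ref{obs:dual} and Lemma~\ref{lem:convert} give $\val(\phi_k)\leq\opt\leq Z^*$. So when we stop, $Z^*\leq\opt+2\eps$. We output $Z^*$ and the flow that Lemma~\ref{lem:convert} produces from the best round. Dividing $\eps$ by a constant at the outset absorbs this error and those of the initial perturbation and rounding.
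\end{proof}

\begin{corollary}\label{cor:main}
Suppose disjoint polygonal obstacles and distinct terminals are given by $n$ points in total, and all coordinates and demands are integers bounded by $U$ in absolute value. Each of the following can be computed within a factor $1+\eps$ of optimal, under the geodesic distance, in $n^{1+o(1)}\log^{O(1)}(U/\eps)$ expected time:
\begin{enumerate}
\item a minimum-cost transportation plan, and with it the earth mover's distance;
\item a minimum-cost matching of any prescribed size $k$ between red and blue terminals, and in particular a perfect one.
\end{enumerate}
\end{corollary}
\begin{proof}
The first problem is the case without links. For the second, add a node with supply $k$ and a link from it to each red point, and a node with demand $k$ and a link to it from each blue point. All links have capacity one and cost zero. In the flow of Lemma~\ref{lem:convert} no point both sends and receives shipments, so the shipments form a matching of size $k$. Unless there is nothing to ship, $\opt\geq1$ in both problems, so the additive error is also a relative one.
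\end{proof}

We do not know whether an exact optimum among obstacles can be found in almost-linear time on the real RAM.

\end{document}
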